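\documentclass[journal,onecolumn,10pt]{IEEEtran}
\usepackage{amsmath,amssymb,cite}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\fix}{\operatorname{fix}}
\newcommand{\rk}{\operatorname{rank}}

\begin{document}
\title{The Capacity of the Deterministic Relay Channel with Two Relays Is Uncomputable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A channel with one relay has a single-letter capacity formula whenever the relay observes a deterministic function of the inputs, and cooperative binning extends this fact to channels with states. We show that there is no such formula for two relays, even with finite alphabets, a single message, no state and no noise anywhere. For every $\Delta$, we map a Turing machine to a deterministic two-relay channel whose capacity is $\log|\mathcal Y|$ if the machine halts, and at most $\log|\mathcal Y|-\Delta$ otherwise. Hence the capacity of deterministic relay networks cannot be approximated within any fixed number of bits. The same holds for the multiple access channel with three encoders and partial cribbing. In the construction, one relay must forward its observation without loss, while the other must predict random linear views of what the first relay receives and sends. We prove that a nearly optimal first relay essentially permutes time indices. The entropy of the views then counts fixed points of words in these permutations, and optimizing such counts is undecidable.
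\end{abstract}

\section{Introduction}
When the signal at a relay is a function of the channel inputs, the encoder knows what the relay has heard and what it will send. With a single relay, this is enough to determine the capacity. El Gamal and Aref \cite{ea} proved that the partial-decode-forward scheme of Cover and El Gamal \cite{ce} meets the cut-set bound in this case. Kolte \emph{et al.} \cite{kop} replaced decoding at the relay by \emph{cooperative binning}, and solved the case of a state known causally to the encoder and decoder. Gattegno \emph{et al.} \cite{gpso} solved the non-causal case, as well as the two-user multiple access channel (MAC) with one-sided partial cribbing and non-causal states. They identify determinism as the property on which the method rests. This paper asks whether determinism is in fact enough to yield a capacity formula.

For networks with several relays, the question is open even when every link is deterministic. The cut-set bound is tight for deterministic networks without interference \cite{aref,rk} and for linear finite-field networks \cite{adt}. For general deterministic networks, Avestimehr \emph{et al.} \cite{adt} achieved the cut-set expression restricted to independent inputs, and distributed decode-forward \cite{lkk} allows dependent inputs at a cost in rate. For two relays that are fed by bit pipes, Kang \emph{et al.} \cite{klc} and Saeedi Bidokhti and Kramer \cite{sbk} gave bounds below the cut-set bound, which are tight in some ranges of the parameters.

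Undecidability is known for some neighboring problems. Li \cite{li} proved it for the exact solvability of network coding problems and for conditional information inequalities. K\"uhne and Yashfe \cite{ky} and Yashfe \cite{yashfe} proved it for recognizing entropy functions and their limits. These are exact questions about an unbounded number of messages or random variables, and they do not rule out approximating a capacity. Inapproximability is known for channels with memory \cite{epg}.

Our main result is that the capacity of a memoryless deterministic network with \emph{four nodes} and \emph{one message} cannot be approximated by any algorithm. It follows that there is no single-letter or finite-letter formula with computable cardinality bounds, and no computable family of converses that is tight. The number of relays is the smallest possible, by \cite{ea}. Since the channel has no noise, the difficulty comes from cooperation alone.

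The proof uses two deep results. The source of undecidability is the theorem on subgroup tests of Bowen, Chapman, Lubotzky and Vidick \cite{bclv,bcv}, which builds on $\mathrm{MIP}^*=\mathrm{RE}$ \cite{mip}. To pass from arbitrary codes to linear ones, we use the polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao \cite{ggmt}. Three further ideas are borrowed. Using sums of random variables to force algebraic structure is familiar from \cite{li,ky}. Differentiating an entropy with respect to an erasure probability is the method of EXIT functions \cite{mmu}. Conditioning on a sparse random sample is the idea of the pinning lemma \cite{montanari}.

Section \ref{sec:main} states the model and the results. Section \ref{sec:views} introduces an entropy minimization problem and gives an example. Section \ref{sec:pf1} reduces this problem to the relay channel, and Section \ref{sec:pf2} proves that it is undecidable. Section \ref{sec:end} concludes, and the appendices prove three lemmas.

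\section{Problem Definition and Main Results}\label{sec:main}
\subsection{Notation}
Logarithms are to base $2$, and $H_b$ is the binary entropy function. We write $[1:n]=\{1,\dots,n\}$, $x^n=(x_1,\dots,x_n)$ and $x^+=\max\{x,0\}$. Probability mass function is abbreviated PMF. For a $k\times n$ matrix $A$ over $\F$, the row $e$ is $A_e\in\F^n$, the column $i$ is $A(i)\in\F^k$, and their common entry is $A_e(i)$.

\subsection{Deterministic Channel with Two Relays}
The encoder sends $X$, and the relays send $X_{r1}$ and $X_{r2}$. The relays observe $Z_1$ and $Z_2$, and the decoder observes $Y$. All alphabets are finite. At each time, $Z_1$, $Z_2$ and $Y$ are fixed functions of $(X,X_{r1},X_{r2})$. A channel is specified by the tables of these three functions.

\begin{definition}[Code]
An $(R,n)$ code consists of an encoder $x^n:[1:2^{nR}]\to\mathcal X^n$, relay functions $x_{rj,i}:\mathcal Z_j^{i-1}\to\mathcal X_{rj}$ for $j=1,2$ and $i\in[1:n]$, and a decoder $\hat m:\mathcal Y^n\to[1:2^{nR}]$.
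\end{definition}

\begin{definition}[Achievable rate]
A rate $R$ is achievable if there are $(R,n)$ codes whose error probability, for a uniform message, tends to zero as $n\to\infty$. The capacity $C$ is the supremum of the achievable rates.
\end{definition}

\begin{theorem}\label{thm:main}
There is an algorithm that takes a Turing machine and a positive integer $\Delta$, and outputs a deterministic channel with two relays such that
\begin{subequations}
\begin{align}
C&=\log|\mathcal Y| &&\text{if the machine halts},\\
C&\le\log|\mathcal Y|-\Delta &&\text{if it does not halt}.
\end{align}
\end{subequations}
In this channel $X=(Z_1,Z_2)$, so each relay hears one component of the encoder's input and nothing else.
\end{theorem}

The proof is in Section \ref{sec:pf1}. For comparison, the capacity with one relay is $\max_{p_{X,X_r}}\min\{H(Y),H(Y,Z|X_r)\}$ \cite{ea}.

By a \emph{finite-letter formula} we mean the maximum of a minimum of finitely many rational linear combinations of entropies. The maximum is over joint PMFs of the variables in finitely many channel uses and of auxiliary variables. It may be subject to finitely many non-strict inequalities between such combinations, which covers Markov chains. The expressions and the alphabet sizes must be computable from the channel. The formulas in \cite{ea,kop,gpso} have this form.

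\begin{corollary}\label{cor:formula}
Fix any $\Delta_0\ge0$. No algorithm, given a deterministic channel with two relays, lists upper bounds on $C$ whose infimum is always at most $C+\Delta_0$. In particular, no finite-letter formula is within $\Delta_0$ bits of $C$ for all such channels.
\end{corollary}

\emph{Proof:} Apply Theorem \ref{thm:main} with $\Delta\ge\Delta_0+1$, and run the Turing machine and the listing in parallel. Exactly one of two things happens: the machine halts, or a bound smaller than $\log|\mathcal Y|-1/2$ is listed. This would decide the halting problem.

For the second claim, evaluate the formula on finer and finer grids of PMFs. On each grid, relax the constraints and increase the objective by the explicit modulus of continuity of entropy. By compactness, this lists upper bounds that converge to the value of the formula. Adding $\Delta_0$ to each gives a list that the first claim forbids, with $2\Delta_0$ in place of $\Delta_0$. \hfill$\square$

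\subsection{Multiple Access Channel with Partial Cribbing}
Consider a deterministic MAC with three encoders, in which Encoders 2 and 3 each observe, strictly causally, a function of the input of Encoder 1. This is the one-sided partial cribbing of \cite{ap,gpso}, with one more encoder and no state.

\begin{corollary}
The largest rate $R_1$ in the capacity region of this MAC cannot be approximated within any fixed number of bits by an algorithm.
\end{corollary}

\emph{Proof:} Regard the relays in Theorem \ref{thm:main} as Encoders 2 and 3. A relay code is a MAC code with $R_2=R_3=0$. Conversely, fixing the best values of the second and third messages turns a MAC code into a relay code. So the largest $R_1$ equals $C$. \hfill$\square$

\section{Two Sequences Under Random Views}\label{sec:views}
\subsection{The Entropy of the Views}
Let $a,b\in\F^k$. A \emph{left form} is a linear function of $a$, and a \emph{right form} is a linear function of $b$. A \emph{view} is a set of forms. A \emph{view law} $\mu$ is a PMF on views under which the set of left forms is independent of the set of right forms.

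Let $A$ and $B$ be jointly distributed random $k\times n$ matrices over $\F$. Draw views $\Lambda_1,\dots,\Lambda_n$ i.i.d.\ from $\mu$, independently of $(A,B)$. At time $i$, the values $f(A(i),B(i))$ for $f\in\Lambda_i$ are \emph{shown}. Define
\begin{align}
F(A,B;\mu)=\frac1nH(\text{all shown values}\,|\,\Lambda^n).
\end{align}
The pair $(A,B)$ is \emph{$\eta$-uniform} if $H(A)\ge n(k-\eta)$ and $H(B)\ge n(k-\eta)$. It is a \emph{permutation code} if $A$ is uniform and each row of $B$ is a fixed permutation of the same row of $A$.

\begin{theorem}\label{thm:views}
There is an algorithm that takes a Turing machine and outputs an integer $k$, a rational view law $\mu$, and rationals $\theta$, $\zeta>0$ and $\eta>0$ with the following properties.
\begin{enumerate}
\item If the machine halts, some permutation code has $F(A,B;\mu)\le\theta-\zeta$.
\item If it does not halt, every $\eta$-uniform pair, of any length $n$, has $F(A,B;\mu)>\theta+\zeta$.
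\end{enumerate}
\end{theorem}

\subsection{An Example: Entropy Counts Fixed Points}
Let $k=2$. Every view contains $b_1+b_2$ and exactly one of $a_1,a_2$, chosen by a fair coin. Take $B_1=A_1$ and $B_2(i)=A_2(\tau(i))$ for a permutation $\tau$. The right forms show the sum of each pair $\{A_1(i),A_2(\tau(i))\}$. If $\tau(i)=i$, one member of the pair is always shown too. Otherwise, neither is shown with probability $1/4$. Hence
\begin{align}
F=\tfrac74+\tfrac14\cdot(\text{fraction of fixed points of }\tau).
\end{align}
However, the map $B_1=A_1+A_2$, $B_2=A_2$ is not a permutation code, and it achieves $F=3/2$. Most of the proof of Theorem \ref{thm:views} goes into making such alternatives unprofitable.

\section{Proof for Theorem \ref{thm:main}}\label{sec:pf1}
Let $k,\mu,\theta,\zeta,\eta$ be given by Theorem \ref{thm:views}. Let $q$ be a multiple of the denominators of the left and right marginals of $\mu$, and put $Q=q^2$. Choose a map $\Lambda(\cdot)$ from $[1:q]^2$ to views such that the first index determines the left forms, the second determines the right forms, and a uniform pair of indices gives the law $\mu$. Define
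\begin{align}
\gamma=Q^{-2}+H_b(2/Q),\qquad \beta=\sqrt\gamma+2/Q .
\end{align}
Take $q$ large enough that $\gamma\le\eta$, $\beta\le1/2$ and
\begin{align}\label{eq:small}
H_b(\beta)+\beta(\log Q+2k)\le\zeta/4,
\end{align}
and that there is an alphabet $\mathcal D$ with
\begin{align}\label{eq:pipe}
\big|\log|\mathcal D|-\log Q-\theta\big|\le\zeta/4 .
\end{align}
Such a $q$ can be found by search.

The channel is as follows. The encoder sends $X=(A,D)\in\F^k\times\mathcal D$. Relay 1 observes $A$ and sends $B\in\F^k$. Relay 2 observes $D$ and sends $(L,V)$, where $L\in[1:q]^2$ and $V$ lists a claimed value $V_f\in\F$ for each form $f$. The output alphabet is $\mathcal Y=\F^k\times[1:q]^2$, and
\begin{align}
Y=\begin{cases}(B,L)&\text{if }V_f=f(A,B)\text{ for all }f\in\Lambda(L),\\ y_0&\text{otherwise,}\end{cases}
\end{align}
where $y_0$ is a fixed element of $\mathcal Y$. In the second case we say that the use \emph{fails}. Clearly $C\le\log|\mathcal Y|=k+\log Q$.

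\subsection{Direct}
Suppose that the machine halts, and take a permutation code of length $n_0$ with $F\le\theta-\zeta$. We use $N$ blocks whose length $n$ is a multiple of $n_0$. Let $\Pi$ apply the permutation code to each of the $n/n_0$ sub-blocks.

\emph{Message:} For $j\in[2:N-1]$, the $j$th part of the message is a uniform triple $(A^{(j)},L_1^{(j)},L_2^{(j)})$, with $A^{(j)}\in\F^{k\times n}$ and $L_1^{(j)},L_2^{(j)}\in[1:q]^n$. The triples with $j\in\{0,1,N\}$ are constants known to all nodes.

\emph{Codebook:} Let $W^{(j)}$ consist of $L_1^{(j)}$, $L_2^{(j)}$, the left values of $A^{(j)}$ selected by $L_1^{(j)}$, and the right values of $\Pi A^{(j)}$ selected by $L_2^{(j)}$. Its sub-blocks are i.i.d., each with entropy $n_0(\log Q+F)$. By \eqref{eq:pipe}, this is less than $n_0\log|\mathcal D|$. Fix a source code that represents $W^{(j)}$ by an element of $\mathcal D^n$ with vanishing error probability.

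\emph{Encoder:} In block $j$, send $A^{(j)}$ and the representation of $W^{(j+1)}$.

\emph{Relays:} In block $j$, Relay 1 sends $\Pi A^{(j-1)}$. Relay 2 sends the indices $(L_1^{(j)},L_2^{(j-1)})$. It reads the required left values from $W^{(j)}$ and the required right values from $W^{(j-1)}$, both of which it has already received.

\emph{Decoder:} Read all indices from the output, and invert $\Pi$.

\emph{Analysis of error probability:} If the source code makes no error, no use fails and the message is recovered. So the error probability vanishes as $n\to\infty$ for fixed $N$. The rate is $\frac{N-2}{N}\log|\mathcal Y|$, and therefore $C=\log|\mathcal Y|$.

\subsection{Converse}
Suppose that the machine does not halt and that $C>\log|\mathcal Y|-Q^{-2}$. By Fano's inequality, there is a code with
\begin{align}
H(Y^n)\ge n(\log|\mathcal Y|-Q^{-2}).
\end{align}
From here on, $A$ and $B$ denote the $k\times n$ matrices sent by this code.

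By concavity of entropy and Pinsker's inequality, the time-averaged PMF of $Y_i$ is within total variation $1/Q$ of uniform. So $y_0$ has average probability at most $2/Q$, and the expected fraction of failures is at most $2/Q$. Now
\begin{align}
H(A,L^n)\stackrel{(a)}{\ge}H(B,L^n)\stackrel{(b)}{\ge}H(Y^n)-nH_b(2/Q)\ge n(k+\log Q-\gamma),
\end{align}
where:\\
(a) holds because $B$ is a function of $A$,\\
(b) holds because $Y^n$ is a function of $(B,L^n)$ and the set of failures.

Thus $(A,B)$ is $\eta$-uniform, and $H(L^n|A)\ge n(\log Q-\gamma)$.

Marton's inequality \cite{marton} states that a PMF on a product of $n$ alphabets, at divergence $d$ nats from a product PMF, can be coupled with it so that the expected number of disagreements is at most $\sqrt{nd/2}$. Apply it to $L^n$ for each value of $A$, and use Jensen's inequality. We obtain a uniform sequence $\tilde L^n$, independent of $(A,B)$, that differs from $L^n$ in at most $n\sqrt\gamma$ places on average.

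Call time $i$ \emph{bad} if it fails or $\tilde L_i\ne L_i$. The expected fraction of bad times is at most $\beta$. The sequence $\tilde L^n$ and the values shown by the views $\Lambda(\tilde L_i)$ can be reconstructed from three things: $(L^n,V^n)$, the set of bad times, and $(\tilde L_i,A(i),B(i))$ at the bad times. Since $(L^n,V^n)$ is a function of $D^n$,
\begin{align}
\log Q+F(A,B;\mu)\le\log|\mathcal D|+H_b(\beta)+\beta(\log Q+2k).
\end{align}
By \eqref{eq:small} and \eqref{eq:pipe}, $F(A,B;\mu)\le\theta+\zeta/2$. This contradicts Theorem \ref{thm:views}. Hence $C\le\log|\mathcal Y|-Q^{-2}$.

Finally, group $\Delta Q^2$ uses of the channel into one use of a new channel of the same form. A code for the new channel is a code for the old one, so the gap grows to at least $\Delta$. The direct part still applies, with $n$ a multiple of $\Delta Q^2$. \hfill$\square$

\section{Proof for Theorem \ref{thm:views}}\label{sec:pf2}
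\subsection{Subgroup Tests}
A \emph{subgroup test} consists of a finite set $\mathcal S$ of generators, a finite set $\mathcal W$ of words in the generators and their inverses, and a rational acceptance probability $\pi(U)$ for each $U\subseteq\mathcal W$. For permutations $\tau=(\tau_g)_{g\in\mathcal S}$ of $[1:n]$, its value is
\begin{align}
\val(\tau)=\frac1n\sum_{i=1}^n\pi\big(\{w\in\mathcal W:\ w(\tau)\text{ fixes }i\}\big).
\end{align}
The following is obtained by composing the reduction from tailored games to subgroup tests in \cite{bclv} with the main theorem of \cite{bcv}.

\begin{theorem}[\cite{bclv,bcv}]\label{thm:bclv}
There is an algorithm that maps a Turing machine to a subgroup test and a rational $\lambda>0$ with the following properties. If the machine halts, then $\val(\tau)=1$ for some $n$ and $\tau$. Otherwise, $\val(\tau)\le1-\lambda$ for all $n$ and $\tau$.
\end{theorem}

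We may assume that $\mathcal W$ is nonempty, that it does not contain the empty word, and that every generator occurs in it. Expand $\pi$ as a multilinear polynomial in the indicators of the words. This gives
\begin{align}\label{eq:val}
\val(\tau)=c_\emptyset+\sum_{U\ne\emptyset}c_U\fix_\tau(U),
\end{align}
where the $c_U$ are rational and $\fix_\tau(U)$ is the fraction of points fixed by all words in $U$.

\subsection{The View Law}
We build a graph $\mathcal G$ whose vertices will index the rows of $A$ and $B$. Each vertex $e$ has a color $g(e)\in\mathcal S\cup\{0\}$. Each edge is of one of three kinds: \emph{left}, \emph{right} or \emph{double}.

\emph{Trees:} For each nonempty $U\subseteq\mathcal W$, take a new root of color $0$. For each $w\in U$ with $t$ letters, attach to the root a path of $2t$ new vertices. Its edges are alternately left and right, starting with left. List the letters of $w$ in the order in which they act. If the $j$th letter is $g$, the $j$th right edge leads from color $g$ to color $0$. If it is $g^{-1}$, that edge leads from color $0$ to color $g$.

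Call the resulting tree $\mathcal T_U$, and let $m_U$ be its number of edges. Its \emph{terminals} are the root and the far ends of the paths. Put
\begin{align}
m=\max_Um_U,\qquad r=7m+8,\qquad \ell=r+2 .
\end{align}

\emph{Legs:} For each color, add a \emph{hub} of that color. Join every tree vertex to the hub of its color by a path of $\ell$ double edges, through new vertices of the same color. A cycle in $\mathcal G$ contains at least two whole legs, so its length is at least $2\ell$.

Number the vertices $1,\dots,k$, and set $p_1=1/2$ and $p_{e+1}=p_e^2/4$. Let $s>0$ be a small rational. The \emph{reference law} $\mu_0$ includes the following forms independently:
\begin{itemize}
\item[--] the \emph{coordinates} $a_e$ and $b_e$, each with probability $p_e$;
\item[--] the \emph{sum} $a_e+a_{e'}$ for each left or double edge $\{e,e'\}$, with probability $s$;
\item[--] the \emph{sum} $b_e+b_{e'}$ for each right or double edge $\{e,e'\}$, with probability $s$.
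\end{itemize}

The law $\mu$ differs from $\mu_0$ only in the joint law of the left coordinates at the terminals of each tree. Under $\mu$, the set of terminals $e$ of $\mathcal T_U$ for which $a_e$ is included equals $I$ with probability
\begin{align}\label{eq:nu}
\nu_U(I)=\prod_{e\in I}p_e\prod_{\text{terminal }e\notin I}(1-p_e)+(-1)^{|I|}\epsilon_U .
\end{align}
These sets are independent of each other and of all other forms. The perturbation is
\begin{align}
\epsilon_U=\frac{c_U}{\kappa_U}\,s^{r-m_U},\qquad
\kappa_U=\frac{\prod_{e\in\mathcal T_U}(1-p_e)^2}{\prod_{\text{terminal }e}(1-p_e)} .
\end{align}

For a view $E$, let $\rho(E)$ be the rank of its forms after substituting $b=a$. Define
\begin{align}
F_0=\sum_E\mu_0(E)\rho(E),\qquad
\theta=F_0-s^r\Big(1-c_\emptyset-\frac\lambda2\Big),\qquad
\zeta=\frac{\lambda s^r}4,\qquad \eta=s^{r+1}.
\end{align}

Below, $c$ denotes a positive constant that may change from line to line. This constant, the constants in $O(\cdot)$, and the meaning of ``$s$ small'' depend only on the test and on $\lambda$. They do not depend on $s$, $n$ or $(A,B)$. All of them come from explicit estimates and can be computed, so the algorithm can choose a suitable $s$. In particular, for small $s$, every $\nu_U(I)$ is at least $c$.

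\subsection{Direct}
Let $\sigma=(\sigma_g)_{g\in\mathcal S\cup\{0\}}$ be permutations of $[1:n]$. Write $F(\sigma;\cdot)$ for the value of the permutation code
\begin{align}
B_e(\sigma_{g(e)}(i))=A_e(i),
\end{align}
and put $\tau_g=\sigma_0^{-1}\sigma_g$.

\begin{lemma}[Permutation codes]\label{lem:perm}
For small $s$ and every $\sigma$:
\begin{enumerate}
\item $F(\sigma;\mu_0)=F_0+O(s^{r+1})$.
\item As a function of the PMFs $\nu_U$, with the rest of $\mu_0$ fixed, $F(\sigma;\cdot)$ has second derivatives $O(1)$.
\item $F(\sigma;\mu)-F(\sigma;\mu_0)=-s^r(\val(\tau)-c_\emptyset)+O(s^{r+1})$.
\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{app:perm}. If the machine halts, take $\tau$ with $\val(\tau)=1$, let $\sigma_0$ be the identity, and let $\sigma_g=\tau_g$. Then
\begin{align}
F(\sigma;\mu)=\theta-2\zeta+O(s^{r+1})\le\theta-\zeta
\end{align}
for small $s$.

\subsection{Converse}
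We need two more lemmas. The first says that no pair does appreciably better than $F_0$ under the reference law. The second says that a pair which comes close to $F_0$ behaves like a mixture of permutation codes. Let $\mu_e$ be the view law that includes only $a_e$ and $b_e$, independently, each with probability $p_e$.

\begin{lemma}[Lower bound]\label{lem:lower}
For small $s$, every $\eta$-uniform pair satisfies $F(A,B;\mu_0)\ge F_0-O(\eta)$. Suppose also that $F(A,B;\mu_0)\le F_0+\alpha$ with $\alpha\ge0$, and let $\delta=(\alpha+\eta)/s^2$. Then
\begin{subequations}\label{eq:struct}
\begin{align}
H(B_e|A_e)&=O(\delta)n&&\text{for every vertex }e,\label{eq:s1}\\
H(A_e+A_{e'},B_e+B_{e'})&\le n+O(\delta)n&&\text{for every double edge }\{e,e'\},\label{eq:s2}\\
F(A,B;\mu_e)&\le2p_e-p_e^2+O(\delta)&&\text{for every vertex }e.\label{eq:s3}
\end{align}
\end{subequations}
\end{lemma}

\begin{lemma}[Rigidity]\label{lem:rigid}
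Let $(A,B)$ be $\eta$-uniform and satisfy \eqref{eq:struct}, with $\eta\le\delta\le1$. Then there is a random tuple of permutations $\sigma$ such that, for every view law $\mu'$,
\begin{align}\label{eq:close}
\big|F(A,B;\mu')-\E F(\sigma;\mu')\big|=O(\delta^{1/3}).
\end{align}
\end{lemma}

The proofs are in Appendices \ref{app:lower} and \ref{app:rigid}. The error in \eqref{eq:close} is much larger than $\zeta$. We therefore apply \eqref{eq:close} only to derivatives with respect to the view law, which are then multiplied by the small numbers $\epsilon_U$.

Suppose that the machine does not halt, and that an $\eta$-uniform pair has $F(A,B;\mu)\le\theta+\zeta$. Abbreviate $F(\cdot)=F(A,B;\cdot)$.

For a nonempty set $I$ of terminals of $\mathcal T_U$, let $v_{U,I}$ be the direction that moves mass in $\nu_U$ from $\emptyset$ to $I$. The derivative of $F$ in this direction is
\begin{align}\label{eq:exit}
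\frac1n\sum_{i=1}^nH\big((A_e(i))_{e\in I}\,\big|\,O_i\big).
\end{align}
Here $O_i$ consists of all views and shown values, except those for the left terminal coordinates of $\mathcal T_U$ at time $i$. The derivative lies in $[0,k]$. It does not increase along $v_{U,I}$, because moving in that direction only shows more values. So $F$ is concave along $v_{U,I}$.

Since $\sum_I(-1)^{|I|}=0$, the step from $\mu_0$ to $\mu$ is
\begin{align}\label{eq:step}
\sum_U\sum_{I\neq\emptyset}(-1)^{|I|}\epsilon_U\,v_{U,I},\qquad\text{with }\epsilon_U=O(s^{r-m}).
\end{align}
The derivatives are bounded, so $F(\mu_0)\le F_0+O(s^{r-m})$. Lemmas \ref{lem:lower} and \ref{lem:rigid} now apply with $\delta=O(s^{r-m-2})=O(s^{6m+6})$. They give a function $\bar F=\E F(\sigma;\cdot)$ with
\begin{align}
|F-\bar F|=O(s^{2m+2})\quad\text{on all view laws}.
\end{align}

Fix a point on the segment from $\mu_0$ to $\mu$, and a direction $v=v_{U,I}$. For small $s$, we can move a distance $u=s^{m+1}$ either way along $v$ and still have a view law. By concavity, $\partial_vF$ lies between the forward and backward difference quotients of $F$ with step $u$. These differ from the quotients of $\bar F$ by $O(s^{2m+2}/u)$. The quotients of $\bar F$ differ from $\partial_v\bar F$ by $O(u)$, by part 2 of Lemma \ref{lem:perm}. Hence
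\begin{align}\label{eq:deriv}
|\partial_vF-\partial_v\bar F|=O(s^{m+1}).
\end{align}
Therefore
\begin{subequations}
\begin{align}
F(\mu)&\stackrel{(a)}{\ge}F(\mu_0)+\bar F(\mu)-\bar F(\mu_0)-O(s^{r+1})\\
&\stackrel{(b)}{\ge}F_0-s^r\big(\E\val(\tau)-c_\emptyset\big)-O(s^{r+1})\\
&\stackrel{(c)}{\ge}\theta+2\zeta-O(s^{r+1}),
\end{align}
\end{subequations}
where:\\
(a) is obtained by integrating \eqref{eq:deriv} along the step \eqref{eq:step},\\
(b) uses the first claim of Lemma \ref{lem:lower} and part 3 of Lemma \ref{lem:perm},\\
(c) uses $\val(\tau)\le1-\lambda$, from Theorem \ref{thm:bclv}.

For small $s$ the last expression exceeds $\theta+\zeta$, a contradiction. \hfill$\square$

\section{Conclusions and Final Remarks}\label{sec:end}
Determinism yields a capacity formula for one relay, and it does not for two. In our channel the encoder can predict every signal in the network, as in the channels solved by cooperative binning. What it cannot do is describe the signals of one relay to the other free of charge. The cost of that description depends on how the first relay rearranges symbols in time, and no algorithm bounds the block length needed for a nearly optimal rearrangement.

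The theorem has limits. The alphabets that it produces are extremely large, so formulas may still exist for small alphabets or for structured classes. The construction uses the direct link from the encoder to the decoder, and it does not settle the deterministic diamond network, where that link is absent. It also does not address the question, raised in \cite{gpso}, of extending cooperative binning to a noisy link.

\appendices
\section{Proof for the permutation code lemma}\label{app:perm}
Define a graph $\mathcal G_\sigma$ whose vertices are the bits $(e,i)$ of $A$. A left edge $\{e,e'\}$ of $\mathcal G$ joins $(e,i)$ to $(e',i)$. A right edge joins $(e,i)$ to $(e',\sigma_{g(e')}^{-1}\sigma_{g(e)}(i))$. For a double edge the two rules agree, and we keep a single edge. Then $\mathcal G_\sigma$ is a covering graph of $\mathcal G$. Every sum form, at every time, is the sum of the two bits on an edge of $\mathcal G_\sigma$.

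Call an edge \emph{open} if its sum is shown. Edges are open independently, with probability $s$, or $2s-s^2$ for double edges. A \emph{cluster} is a connected component under the open edges. Call a cluster \emph{hidden} if none of its bits is shown as a left or right coordinate. The shown values are linear functions of the uniform matrix $A$, and their rank is $kn$ minus the number of hidden clusters. So, for any choice of the PMFs $\nu_U$,
\begin{align}\label{eq:cluster}
F(\sigma;\cdot)=k-\frac1n\sum_{\mathcal C}\Pr[\mathcal C\text{ is a cluster}]\,\Pr[\text{no bit of }\mathcal C\text{ is shown}],
\end{align}
where $\mathcal C$ ranges over sets of bits. Degrees are at most $k$. Hence, for fixed $j$, the cluster of a given bit has at least $j$ open edges with probability $O(s^j)$. Its expected size is at most $2$ if $4sk\le1$.

\emph{Part 1:} The number of hidden clusters is the sum, over all bits, of the indicator that the bit's cluster is hidden, divided by the size of that cluster. Cycles in $\mathcal G$ have length at least $2\ell$. So the ball of radius $\ell-1$ around $(e,i)$ maps isomorphically onto the ball around $e$. Under $\mu_0$, edges and coordinates have the same joint law in the two balls. A cluster reaches the boundary of the ball with probability $O(s^{\ell-1})=O(s^{r+1})$. Thus $F(\sigma;\mu_0)$ is within $O(s^{r+1})$ of its value for $n=1$, which is $F_0$.

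\emph{Part 2:} The last probability in \eqref{eq:cluster} is a product of at most $2|\mathcal C|$ factors in $[0,1]$, each affine in the PMFs $\nu_U$. Its second derivatives are therefore $O(|\mathcal C|^2)$. The sum $\frac1n\sum_{\mathcal C}\Pr[\mathcal C\text{ is a cluster}]\,|\mathcal C|^2$ equals $\frac1n$ times the sum, over all bits, of the expected cluster size. It is at most $2k$.

\emph{Part 3:} By \eqref{eq:nu}, consider the probability that a given set of terminals of $\mathcal T_U$ has no left coordinate shown at time $i$. It does not depend on $\epsilon_U$ unless the set contains all the terminals, and in that case it increases by $\epsilon_U$. Differentiating \eqref{eq:cluster} at $\mu_0$ gives
\begin{align}\label{eq:first}
\frac{\partial F(\sigma;\cdot)}{\partial\epsilon_U}=-\frac1n\sum_{i=1}^n\E\left[\mathbf 1\{\mathcal C_i\text{ contains }(e,i)\text{ for every terminal }e\}\,
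\frac{\prod_{(e,j)\in\mathcal C_i}(1-p_e)^2}{\prod_{\text{terminal }e}(1-p_e)}\right],
\end{align}
where $\mathcal C_i$ is the cluster of the root of $\mathcal T_U$ at time $i$.

Clusters with more than $m_U$ open edges contribute $O(s^{m_U+1})$. Suppose that $\mathcal C_i$ has at most $m_U$ open edges and that the indicator equals $1$. A simple path in $\mathcal G$ between two terminals that leaves $\mathcal T_U$ has length at least $2\ell>m_U$. So the projection of $\mathcal C_i$ contains all of $\mathcal T_U$, and $\mathcal C_i$ is the lift of $\mathcal T_U$ that starts at time $i$.

In this lift, a left edge keeps the time index. A right edge applies $\tau_g$ when it leads from color $g$ to color $0$, and $\tau_g^{-1}$ in the opposite direction. The path of the word $w$ thus ends at time $w(\tau)(i)$. So the lift contains all the required bits exactly when every word in $U$ fixes $i$. It is a cluster with probability $s^{m_U}(1+O(s))$, and the fraction in \eqref{eq:first} is then $\kappa_U$. Hence
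\begin{align}
\frac{\partial F(\sigma;\cdot)}{\partial\epsilon_U}=-\kappa_Us^{m_U}\big(\fix_\tau(U)+O(s)\big).
\end{align}
Multiply by $\epsilon_U$, sum over $U$, and use \eqref{eq:val}. By part 2, the Taylor remainder is $O(s^{2r-2m})=O(s^{r+1})$. \hfill$\square$

\section{Proof for the lower bound lemma}\label{app:lower}
For a view $E$, let $h(E)$ be $\frac1n$ times the joint entropy of the values of its forms at all $n$ times. Define
\begin{align}
x(E)=h(E)-\rho(E),\qquad \xi=\frac1n\sum_e\big[H(A_e|B_e)+H(B_e|A_e)\big].
\end{align}
By $\eta$-uniformity, any $t$ rows of $A$ have entropy at least $n(t-\eta)$. Any one row has entropy at least $n(1-\eta)$ given all the others. The same holds for $B$.

\emph{Step 1 (removing the time index):} Let $S\subseteq[1:n]$ contain each point independently with probability $p$, and let $S$ be independent of $(f^n,Z)$. The chain rule gives Shearer's inequality
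\begin{align}\label{eq:shearer}
H(f_S,Z|S)\ge H(Z)+p\sum_iH(f_i|f^{i-1},Z)=(1-p)H(Z)+pH(f^n,Z).
\end{align}
Applying it to one form at a time,
\begin{align}\label{eq:global}
F(A,B;\mu_0)\ge\sum_E\mu_0(E)h(E)=F_0+\sum_E\mu_0(E)x(E).
\end{align}

\emph{Step 2 (all views):} We claim that, for every view $E$ in the support of $\mu_0$,
\begin{align}\label{eq:all}
x(E)\ge-k(\xi+\eta).
\end{align}
Choose $\rho(E)$ forms of $E$ that remain independent when $b=a$. They form a forest, if a coordinate is regarded as an edge to an extra vertex. So they can be ordered such that each involves a vertex $e$ that no earlier form involves. Given all rows of $A$ and $B$ other than the $e$th ones, the values of this form determine $A_e$ or $B_e$. Their conditional entropy is therefore at least $n(1-\eta-\xi)$. The chain rule gives \eqref{eq:all}.

\emph{Step 3 (views without sums):} Let $\bar x$ be the mean of $x(E)$ under $\mu_0$, given that $E$ contains no sum. Put
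\begin{align}
d_t=\frac1nH(A_1,\dots,A_t,B_1,\dots,B_t)-t\ge-\eta,\qquad d_0=0,\qquad d=\sum_td_t^+ .
\end{align}
Condition on all rows with index below $t$. The pair $(A_t,B_t)$ then has entropy $n(1+d_t-d_{t-1})$, and each of $A_t$ and $B_t$ has entropy at least $n(1-\eta-d_{t-1})$. For a view without sums, this gives
\begin{align}\label{eq:coord}
x(E)\ge\sum_{t:\ a_t\in E\text{ and }b_t\in E}d_t\ -\sum_{t:\ a_t\in E\text{ or }b_t\in E}d_{t-1}\ -\ k\eta .
\end{align}
On averaging, the coefficient of $d_t$ is at least $p_t^2-2p_{t+1}=p_t^2/2$. Hence
\begin{align}\label{eq:x1}
\bar x\ge cd-O(\eta).
\end{align}
Also, \eqref{eq:coord} shows that $x(E)\ge-d-2k\eta$ for every view without sums, while
\begin{align}
x(\{a_e,b_e\})\ge\frac1{2n}\big[H(A_e|B_e)+H(B_e|A_e)\big]-\eta .
\end{align}
These two bounds give $\bar x\ge c\xi-d-O(\eta)$. Eliminating $d$ by \eqref{eq:x1}, we obtain $\bar x\ge c\xi-O(\eta)$.

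\emph{Step 4 (adding the sums):} A view contains a sum with probability $O(s)$. By \eqref{eq:all}, such views lower the mean of $x(E)$ by at most $O(s)(\xi+\eta)$. For small $s$, this is absorbed by Step 3.

The view that consists of just the two sums of a double edge has $\rho(E)=1$ and probability at least $cs^2$. Let $\xi'$ be the sum of $x(E)^+$ over these views. Then
\begin{align}\label{eq:stab}
\sum_E\mu_0(E)x(E)\ge c\xi+cs^2\xi'-O(\eta).
\end{align}
Together with \eqref{eq:global}, this proves the lower bound, \eqref{eq:s1} and \eqref{eq:s2}.

\emph{Step 5 (one row):} In Step 1, apply \eqref{eq:shearer} first to all forms other than $a_e$ and $b_e$. The term in which none of these other forms is present has weight at least $c$, and it equals $F(A,B;\mu_e)$. Keep this term, and apply \eqref{eq:shearer} to $a_e$ and $b_e$ in all other terms. We get
\begin{align}
c\Big[F(A,B;\mu_e)-\sum_E\mu_e(E)h(E)\Big]\le F(A,B;\mu_0)-\sum_E\mu_0(E)h(E)\le\alpha+O(\eta),
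\end{align}
where the last inequality uses \eqref{eq:stab}. Since $\sum_E\mu_e(E)h(E)\le2p_e-p_e^2+\xi$, this proves \eqref{eq:s3}. \hfill$\square$

\section{Proof for the rigidity lemma}\label{app:rigid}
For random variables $Z,Z'$ in a finite vector space over $\F$, let
\begin{align}
d[Z;Z']=H(\tilde Z+\tilde Z')-\tfrac12H(Z)-\tfrac12H(Z'),
\end{align}
where $\tilde Z$ and $\tilde Z'$ are independent copies of $Z$ and $Z'$. We use two results from \cite{ggmt}.
\begin{itemize}
\item[--] \emph{Entropic Balog--Szemer\'edi--Gowers lemma} (\cite[Lemma A.2]{ggmt}, after Tao \cite{tao}). If $W=Z+Z'$, then
\begin{align}\label{eq:bsg}
\sum_w\Pr[W=w]\;d\big[(Z|W=w);(Z'|W=w)\big]\le3I(Z;Z')+2H(W)-H(Z)-H(Z').
\end{align}
\item[--] \emph{Entropic polynomial Freiman--Ruzsa theorem} (\cite[Theorem 1.8]{ggmt}). For any $Z,Z'$ there is a subspace $\mathcal H$ with $d[Z;U_{\mathcal H}]\le11\,d[Z;Z']$, where $U_{\mathcal H}$ is uniform on $\mathcal H$.
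\end{itemize}

\emph{Step 1 (a linear map):} We first show that for any $Z=(Z_a,Z_b)$ and $Z'$ in $\F^n\times\F^n$, there is an $n\times n$ matrix $T$ with
\begin{align}\label{eq:lin}
H(Z_b+TZ_a)\le H(Z_b|Z_a)+66\,d[Z;Z'].
\end{align}
Take $\mathcal H$ as above, and let $d=d[Z;U_{\mathcal H}]$. We have
\begin{align}
d=H(Z\bmod\mathcal H)+\tfrac12\big(\dim\mathcal H-H(Z)\big),\qquad H(Z)\le H(Z\bmod\mathcal H)+\dim\mathcal H .
\end{align}
So $H(Z\bmod\mathcal H)\le2d$ and $\dim\mathcal H\le H(Z)+2d$.

Let $\mathcal H_1$ be the projection of $\mathcal H$ on the first component, and let $\mathcal H_0=\{y:(0,y)\in\mathcal H\}$. Then $H(Z_a)\le2d+\dim\mathcal H_1$, so
\begin{align}
\dim\mathcal H_0=\dim\mathcal H-\dim\mathcal H_1\le H(Z_b|Z_a)+4d .
\end{align}
Choose $T$ with $(x,Tx)\in\mathcal H$ for all $x\in\mathcal H_1$. The map $(x,y)\mapsto y+Tx$ sends $\mathcal H$ into $\mathcal H_0$. Hence $H(Z_b+TZ_a)\le2d+\dim\mathcal H_0$, which gives \eqref{eq:lin}.

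\emph{Step 2 (the hubs):} Let $e$ be the hub of color $g$, and let $\{e,e'\}$ be a double edge. Put $Z=(A_e,B_e)$, $Z'=(A_{e'},B_{e'})$ and $W=Z+Z'$. By \eqref{eq:s1}, \eqref{eq:s2} and $\eta$-uniformity, the entropies of $Z$, $Z'$ and $W$ are $n+O(\delta)n$. The joint entropy of any two of them is at least $2n-\eta n$. So $I(Z;W)$ and the right side of \eqref{eq:bsg} are both $O(\delta)n$.

Apply \eqref{eq:lin} given each value of $W$, and average using \eqref{eq:bsg}. This gives matrices $T_g(W)$ with
\begin{align}
H(B_e+T_g(W)A_e\,|\,W)=O(\delta)n .
\end{align}
Now generate $K_g$ from $Z$ by the conditional law of $W$ given $Z$. Do this for every color, conditionally independently given $(A,B)$. Let $K=(K_g)_g$ and $T_g=T_g(K_g)$. Then
\begin{align}\label{eq:K}
I(A,B;K)\le\sum_gI(A,B;K_g)=O(\delta)n,\qquad H(B_e+T_gA_e\,|\,K)=O(\delta)n .
\end{align}
Since $H(B_e|K)\le\E\rk T_g+H(B_e+T_gA_e|K)$, the expected corank of $T_g$ is $O(\delta)n$. Adding a matrix whose rank is the corank makes $T_g$ invertible, and \eqref{eq:K} still holds. So we assume that every $T_g$ is invertible.

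\emph{Step 3 (the legs):} Let $R_e=B_e+T_{g(e)}A_e$. Suppose that $H(R_e|K)=O(\delta)n$ and that $\{e,e'\}$ is a double edge. With $J=A_e+A_{e'}$,
\begin{align}
H(R_{e'}|K)\le H(R_{e'}|A_{e'},K)+H(R_{e'}|J,K)+I(A_{e'};J|K).
\end{align}
The first term is $O(\delta)n$ by \eqref{eq:s1}. For the second, note that $R_{e'}=R_e+(B_e+B_{e'})+T_{g(e)}J$. So this term is at most $H(R_e|K)+H(B_e+B_{e'}|J)$, which is $O(\delta)n$ by \eqref{eq:s2}. The third term is at most $2n-H(A_e,A_{e'}|K)$, which is $O(\delta)n$ by \eqref{eq:K}. Moving along the legs, we obtain $H(R_e|K)=O(\delta)n$ for every vertex $e$.

Let $F(T;\cdot)$ be the value of $F$ for a uniform $A$ and $B_e=T_{g(e)}A_e$. Fix the views, and change the entropy of the shown values in three stages.
\begin{itemize}
\item[--] Conditioning on $K$ changes it by at most $I(A,B;K)$.
\item[--] Replacing each $B_e$ by $T_{g(e)}A_e$ changes it by at most $\sum_eH(R_e|K)$.
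\item[--] The shown values are now linear in $A$. Replacing their entropy by their expected rank changes it by at most $kn-H(A|K)$.
\end{itemize}
Each change is $O(\delta)n$. Hence, for every view law $\mu'$,
\begin{align}\label{eq:linclose}
\big|F(A,B;\mu')-\E F(T;\mu')\big|=O(\delta).
\end{align}

\emph{Step 4 (from linear maps to permutations):} Fix an invertible $n\times n$ matrix $T$. Let $\alpha_1,\dots,\alpha_n$ be the standard basis of row vectors, and let $\beta_1,\dots,\beta_n$ be the rows of $T$. Select each $\alpha_i$ with probability $x$ and each $\beta_j$ with probability $y$, independently. Let $\mathcal V$ be the span of the selected vectors, and define
\begin{align}
\phi(x,y)=\frac1n\E\dim\mathcal V,\qquad \psi(x,y)=\phi(x,y)-(x+y-xy).
\end{align}
We claim that for each $p\in(0,1/2]$, some permutation matrix $P$ satisfies
\begin{align}\label{eq:mono}
\rk(T+P)\le14\,\omega^{1/3}n,\qquad\text{where }\omega=\psi(p,p)/p^2 .
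\end{align}

By \eqref{eq:shearer}, $\psi\ge0$. The function $\psi$ is concave in each variable, by submodularity of rank. A nonnegative concave function on $[0,1]$ is at most $1/p$ times its value at $p$. So $\psi\le\omega$ on the whole square.

Reduce all vectors modulo $\mathcal V$. Let $N_{\alpha\beta}$ count the pairs $(i,j)$ with $\alpha_i\equiv\beta_j\not\equiv0$. Let $N_{\alpha\alpha}$ count the ordered pairs $i\ne i'$ with $\alpha_i\equiv\alpha_{i'}\not\equiv0$, and define $N_{\beta\beta}$ in the same way. The second difference of rank with respect to two vectors is $-1$ if they are equal and nonzero modulo the other selected vectors, and $0$ otherwise. Therefore
\begin{align}
\E N_{\alpha\beta}=-n(1-x)(1-y)\,\partial_x\partial_y\phi,\quad
\E N_{\alpha\alpha}=-n(1-x)^2\,\partial_x^2\phi,\quad
\E N_{\beta\beta}=-n(1-y)^2\,\partial_y^2\phi .
\end{align}

Let $(x,y)$ be uniform on $[u,2u]^2$, where $0<u\le1/4$. The mean of $\partial_x\partial_y\psi$ is a second difference of $\psi$ divided by $u^2$, so it is at most $2\omega/u^2$. By concavity, $|\partial_x\psi|\le\omega/u$ for $x\in[u,2u]$. So the mean of $-\partial_x^2\psi$ is at most $2\omega/u^2$, and the same holds for $-\partial_y^2\psi$. It follows that
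\begin{align}
\E\big[N_{\alpha\beta}-N_{\alpha\alpha}-N_{\beta\beta}\big]\ge n\big(1-4u-6\omega/u^2\big).
\end{align}

A nonzero residue class that contains $t$ of the $\alpha_i$ and $t'$ of the $\beta_j$ yields $\min\{t,t'\}$ disjoint pairs, and
\begin{align}
\min\{t,t'\}\ge tt'-t(t-1)-t'(t'-1).
\end{align}
So there is a matching of at least $N_{\alpha\beta}-N_{\alpha\alpha}-N_{\beta\beta}$ pairs $(i,j)$ with $\alpha_i+\beta_j\in\mathcal V$. Extend it to a permutation matrix $P$. The matched rows of $T+P$ lie in $\mathcal V$, and $\E\dim\mathcal V\le4un$. Hence
\begin{align}
\E\rk(T+P)\le n\big(8u+6\omega/u^2\big).
\end{align}
Taking $u=\omega^{1/3}$ proves \eqref{eq:mono}. If $\omega=0$, let $u\to0$ instead. If $\omega^{1/3}>1/4$, the claim is trivial.

\emph{Step 5 (conclusion):} Let $e$ be the hub of color $g$, and apply Step 4 to $T_g$ with $p=p_e$. Here $\phi(p_e,p_e)=F(T;\mu_e)$. So \eqref{eq:s3} and \eqref{eq:linclose} give $\E\omega=O(\delta)$. By \eqref{eq:mono} and Jensen's inequality, there are permutation matrices $P_g$, depending on $K$, with
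\begin{align}
\E\rk(T_g+P_g)=O(\delta^{1/3})n .
\end{align}
Replacing every $T_g$ by $P_g$ changes the rank of any set of shown values by at most $\sum_e\rk(T_{g(e)}+P_{g(e)})$. Together with \eqref{eq:linclose}, this proves \eqref{eq:close}. \hfill$\square$

\begin{thebibliography}{99}
\bibitem{ea} A. El Gamal and M. Aref, ``The capacity of the semideterministic relay channel,'' \emph{IEEE Trans. Inf. Theory}, vol. 28, 1982.
\bibitem{ce} T. M. Cover and A. El Gamal, ``Capacity theorems for the relay channel,'' \emph{IEEE Trans. Inf. Theory}, vol. 25, 1979.
\bibitem{kop} R. Kolte, A. \"Ozg\"ur, and H. Permuter, ``Cooperative binning for semideterministic channels,'' \emph{IEEE Trans. Inf. Theory}, vol. 62, 2016.
\bibitem{gpso} I. B. Gattegno, H. H. Permuter, S. Shamai, and A. \"Ozg\"ur, ``Cooperative binning for semi-deterministic channels with non-causal state information,'' arXiv:1703.08099, 2017.
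\bibitem{aref} M. R. Aref, ``Information flow in relay networks,'' Ph.D. dissertation, Stanford University, 1980.
\bibitem{rk} N. Ratnakar and G. Kramer, ``The multicast capacity of deterministic relay networks with no interference,'' \emph{IEEE Trans. Inf. Theory}, vol. 52, 2006.
\bibitem{adt} A. S. Avestimehr, S. N. Diggavi, and D. N. C. Tse, ``Wireless network information flow: A deterministic approach,'' \emph{IEEE Trans. Inf. Theory}, vol. 57, 2011.
\bibitem{lkk} S. H. Lim, K. T. Kim, and Y.-H. Kim, ``Distributed decode--forward for relay networks,'' \emph{IEEE Trans. Inf. Theory}, vol. 63, 2017.
\bibitem{klc} W. Kang, N. Liu, and W. Chong, ``The Gaussian multiple access diamond channel,'' \emph{IEEE Trans. Inf. Theory}, vol. 61, 2015.
\bibitem{sbk} S. Saeedi Bidokhti and G. Kramer, ``Capacity bounds for diamond networks with an orthogonal broadcast channel,'' \emph{IEEE Trans. Inf. Theory}, vol. 62, 2016.
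\bibitem{li} C. T. Li, ``Undecidability of network coding, conditional information inequalities, and conditional independence implication,'' \emph{IEEE Trans. Inf. Theory}, vol. 69, 2023.
\bibitem{ky} L. K\"uhne and G. Yashfe, ``On entropic and almost multilinear representability of matroids,'' arXiv:2206.03465, 2022.
\bibitem{yashfe} G. Yashfe, ``On the recognition problem for limits of entropy functions,'' arXiv:2509.06302, 2025.
\bibitem{epg} D. Elkouss and D. P\'erez-Garc\'ia, ``Memory effects can make the transmission capability of a communication channel uncomputable,'' \emph{Nature Communications}, vol. 9, 2018.
\bibitem{bclv} L. Bowen, M. Chapman, A. Lubotzky, and T. Vidick, ``The Aldous--Lyons conjecture I: Subgroup tests,'' arXiv:2408.00110, 2024.
\bibitem{bcv} L. Bowen, M. Chapman, and T. Vidick, ``The Aldous--Lyons conjecture II: Undecidability,'' arXiv:2501.00173, 2025.
\bibitem{mip} Z. Ji, A. Natarajan, T. Vidick, J. Wright, and H. Yuen, ``$\mathrm{MIP}^*=\mathrm{RE}$,'' arXiv:2001.04383, 2020.
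\bibitem{ggmt} W. T. Gowers, B. Green, F. Manners, and T. Tao, ``On a conjecture of Marton,'' \emph{Ann. of Math.}, vol. 201, 2025.
\bibitem{mmu} C. M\'easson, A. Montanari, and R. Urbanke, ``Maxwell construction: The hidden bridge between iterative and maximum a posteriori decoding,'' \emph{IEEE Trans. Inf. Theory}, vol. 54, 2008.
\bibitem{montanari} A. Montanari, ``Estimating random variables from random sparse observations,'' \emph{European Trans. Telecommun.}, vol. 19, 2008.
\bibitem{ap} H. Asnani and H. H. Permuter, ``Multiple-access channel with partial and controlled cribbing encoders,'' \emph{IEEE Trans. Inf. Theory}, vol. 59, 2013.
\bibitem{marton} K. Marton, ``A simple proof of the blowing-up lemma,'' \emph{IEEE Trans. Inf. Theory}, vol. 32, 1986.
\bibitem{tao} T. Tao, ``Sumset and inverse sumset theory for Shannon entropy,'' \emph{Combin. Probab. Comput.}, vol. 19, 2010.
\end{thebibliography}
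\end{document}
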